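\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\n}{\mathsf n}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}

\begin{document}

\title[Joinings of earthquake flows]{Classification of joinings for Teichm\"uller horocycle flows and earthquake flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the joinings of the Teichm\"uller horocycle flow on strata of abelian and quadratic differentials without rel. An ergodic joining with an arbitrary flow is either the product or has finite fibers. An ergodic joining of two such strata is either the product or a time shift of a finite linear correspondence. It follows that Thurston's earthquake flow has two-fold minimal self-joinings, and that earthquake flows of different genera are disjoint. A main ingredient is a window lemma for the level sets of the Kontsevich--Zorich cocycle along horocycles.
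\end{abstract}

\maketitle

\section{Introduction}

Ratner's joining theorem \cite{Ra2} says that an ergodic joining of two horocycle flows of finite volume is the product or comes from a common finite cover. Mohammadi and Oh \cite{MO} carried it over to geometrically finite groups, and Pan \cite{Pan} to $\mathbb Z$- and $\mathbb Z^2$-covers. We prove the corresponding theorem on moduli spaces of translation surfaces.

On these spaces the measures invariant under the upper triangular subgroup of $G=\SL_2(\R)$ are classified, by Eskin and Mirzakhani \cite{EM} for one stratum and by Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} for products. The unipotent subgroup $U=\{u_r\}$ is much less understood. Its invariant measures are not classified, and the analogues of Ratner's orbit closure and equidistribution theorems are false \cite{CSW,CW1}. To our knowledge, its joinings have been classified only in cases that reduce to homogeneous dynamics.

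\begin{dfn}
Let $M$ be an affine invariant submanifold of a stratum, or a connected finite cover of one. Let $X$ be its unit area locus and $m$ its affine probability measure. We call $X$ \emph{admissible} if $M$ has rank at least $2$, has no rel, and the second Lyapunov exponent of the Kontsevich--Zorich cocycle on $TM$ is simple.
\end{dfn}

The components of $\mathcal H(2g-2)$, $g\ge2$, are admissible by \cite{AV}. So are the components of strata of quadratic differentials of complex dimension at least $4$ with all singularities of odd order, by \cite{BDGGS}; we view them as affine manifolds through the orientation cover. This includes the principal stratum $\mathcal Q^1\mathcal M_g$ for every $g\ge 2$.

\begin{dfn}
Let $(Y,\nu)$ be a standard probability space with an ergodic action of $U$. A \emph{joining} of $Y$ and $X$ is a probability measure $\mu=\int\delta_y\times\mu_y\,d\nu(y)$ on $Y\times X$ which is invariant under the diagonal action of $U$ and projects to $m$. It has \emph{finite fibers} if $\mu_y$ is finitely supported for a.e.\ $y$.

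A joining of $X_1$ and $X_2$ is a \emph{finite linear joining} if it is $G$-invariant, has finite fibers over both factors, and near almost every point its support is the graph of a real symplectic linear isomorphism in period coordinates.
\end{dfn}

Our main results are the following.

\begin{thm}[Finite fibers]\label{A}
Let $X$ be admissible and let $Y$ be any ergodic flow. An ergodic joining of $Y$ and $X$ either equals $\nu\times m$ or has finite fibers.
\end{thm}

\begin{thm}[Joining classification]\label{B}
Let $X_1,X_2$ be admissible and let $\mu\neq m_1\times m_2$ be an ergodic joining. Then $(\id\times u_c)\mu$ is a finite linear joining for some $c\in\R$.
\end{thm}

\begin{cor}
Every non-trivial factor of the horocycle flow on an admissible $X$ has finite fibers. The horocycle flows on admissible spaces of different dimensions are disjoint.
\end{cor}

Mirzakhani \cite{Mi} proved that the earthquake flow on $\mathcal P^1\mathcal M_g$, with its natural measure, is measurably isomorphic to the horocycle flow on $\mathcal Q^1\mathcal M_g$. For this flow the classification is explicit.

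\begin{thm}[Earthquake flow]\label{C}
For $g\ge2$, every ergodic self-joining of the earthquake flow on $\mathcal P^1\mathcal M_g$ is the product or the graph of a time-$c$ map. Earthquake flows of different genera are disjoint.
\end{thm}

Hence the earthquake flow is its own measurable centralizer and has no non-trivial proper factors (see \cite{dJR}). For continuous symmetries, the centralizer was determined by Arana-Herrera and Wright \cite{AW}.

We do not treat strata with rel. Theorem \ref{A} needs some hypothesis there, as the map forgetting a marked point shows.

\medskip

We now describe the proof. Ratner's method follows two nearby points of one fiber until they are at distance about one. In a stratum the displacement is a polynomial multiplied by the Kontsevich--Zorich cocycle. The logarithm of the cocycle fluctuates without bound along horocycles, so one cannot expect the displacement to have size one for a positive proportion of times. These times behave like returns to a compact set in a space of infinite measure.

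This is the difficulty met in \cite{MO}, and we use the key idea of that paper. One proves a \emph{window lemma}, which says that the sparse set of useful times is not concentrated in a small part of the time interval. The lemma concerns one marginal only, so it applies to every joining. In \cite{MO} it comes from the shadow lemma and holds at all large scales. Ours holds at a set of scales of density one. It comes from the fact that the size of the cocycle carries little entropy, an argument familiar from random walks \cite{KV,BDKY}.

To make up for the missing scales, we show in section \ref{s3} that a non-atomic fiber has usable pairs of points at a set of scales of positive density. In section \ref{s5} we carry such a pair to two different times at which the cocycle has the same size, and compare leafwise measures as in \cite{Li,BQ,EM}. This gives extra invariance, which forces the joining to be the product.

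The measure classification of \cite{BEFR}, which we cite as a preprint, is used in two places. One is Proposition \ref{lines}, where we argue as Chaika and Weiss \cite{CW2} did for the real rel flow. The other is the end of the proof of Theorem \ref{B}.

\medskip
\noindent{\bf Notation.}
Logarithms are to base $2$. We put
\[
g_t=\begin{pmatrix}2^{t/2}&0\\0&2^{-t/2}\end{pmatrix},\qquad
\n=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad u_r=1+r\n ,
\]
so that $g_tu_rg_{-t}=u_{2^tr}$. We set $A=\{g_t\}$ and write $k_\alpha$ for the rotation by $\alpha$. Every $g_t$ and $u_r$ other than the identity is mixing on $X$, by the Howe--Moore theorem. We write $f\ll f'$ if $f\le Cf'$ for a constant $C$, and $f\asymp f'$ if $f\ll f'\ll f$.

\section{Basic properties of the cocycle}\label{s2}

Throughout, $X$ is admissible. We discard the closed invariant null set of its singular points.

\subsection{Period coordinates}
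Locally $M$ is an open subset of $T\times T$, where $T\subset H^1(S,\R)$ is symplectic for the intersection form $\omega$. A point $x$ has coordinates $(a,b)$ and area $\omega(a,b)$, and $G$ acts linearly on the column $(a,b)$. We always identify the fibers of $T$ along $G$-orbits and along straight segments by the flat connection.

The span of $a$ and $b$ is the \emph{tautological plane}. Let $H(x)\ne 0$ be its symplectic complement. Both are constant along $G$-orbits. Let $\|\cdot\|_x$ be the Hodge norm. We use three known results.

\smallskip
\noindent(F1) \cite{Fo} We have $\|v\|_{hx}\le\|h\|\,\|v\|_x$ for $h\in G$. The norm of the cocycle on $H$ along $g_t$ grows like $2^{\lambda t/2+o(t)}$ with $\lambda<1$.

\smallskip
\noindent(F2) \cite[Theorem 1.2]{EFW} The algebraic hull of the cocycle on $T$ is the product of the symplectic groups of the tautological plane and of $H$.

\smallskip
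\noindent(F3) \cite[\S1.3]{BEFR} Every ergodic $AU$-invariant probability measure on $X_1\times X_2$ is $G$-invariant and affine. In particular it is a smooth measure on an immersed submanifold. Near almost every point, this submanifold consists of the pairs of unit area surfaces whose periods lie in $\mathbb L\times\mathbb L$, for a real subspace $\mathbb L\subset T_1\oplus T_2$.

\smallskip
These statements pass to connected finite covers. By (F2), the bundles $H$, $\Sym^2H$ and $H\oplus H$ have no non-trivial $G$-invariant measurable subbundles. Here $G$ acts on $H\oplus H$ linearly on columns $(v,w)$, so that $H\oplus H$ is the bundle of linear maps from the tautological plane to $H$.

By admissibility $\lambda$ is simple, and hence positive. Write $H(x)=E(x)\oplus F(x)$, where $E$ is the top Oseledets line and $F$ is the sum of the other Oseledets spaces. The line $E(x)$ is determined by growth rates along the backward geodesic, so it is constant along $AU$-orbits. Likewise $F$ is constant along orbits of the lower triangular group.

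\subsection{Charts}
Put $V_x=\mathfrak{sl}_2(\R)\oplus H(x)\oplus H(x)$, with the norm
\[
\|(\zeta,v,w)\|_x=\max(|\zeta|,\|v\|_x,\|w\|_x),
\]
where $|\zeta|$ is the largest absolute value of an entry. Given $D=(\zeta,v,w)$, move from $x$ along the straight segment ending at $(1+\zeta)\binom ab+\binom vw$, and rescale to area one. When this is possible we call the result $\exp_xD$. Let $G$ act on $\zeta$ by conjugation. Then
\begin{equation}\label{equi}
h\exp_xD=\exp_{hx}(hD),\qquad \|hD\|_{hx}\le4\|h\|^2\|D\|_x .
\end{equation}
Let $\inj(x)\le 1$ be the supremum of the radii of balls on which $\exp_x$ is defined and injective. By \eqref{equi}, $\log\inj$ has bounded increments along $g_1$. Hence $\log\inj(g_{-t}x)=o(t)$ for a.e.\ $x$.

Write $D=D^++D^-$, where $D^+=(\zeta_{12}\n,v,0)$. The vectors with $D^-=0$ form the space $V_x^+$ of $U$-fixed vectors. By (F1), $\|g_{-t}D^-\|$ is non-decreasing in $t$. Fix a small $\theta\in(0,1)$. Let $\Omega_C$ be the set of $x$ such that, for all $t\ge0$ and $D\in V_x^+$,
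\[
\inj(g_{-t}x)\ge C^{-1}2^{-\theta t/10},\qquad \|g_{-t}D\|_{g_{-t}x}\le C2^{-\theta t}\|D\|_x .
\]
By (F1), $m(\Omega_C)\to1$ as $C\to\infty$. For $x\in\bigcup_C\Omega_C$, flowing backward shows that $\exp_x$ is defined and injective on all of $V_x^+$. We put
\[
\W=\Big\{(x,\exp_xD):x\in\bigcup_C\Omega_C,\ D\in V_x^+\Big\},\qquad
Z_x=\{(c\n,e,0):c\in\R,\ e\in E(x)\}.
\]

\subsection{Two consequences of irreducibility}

\begin{lem}\label{tight}
A finite $U$-invariant measure on the bundle $H$ whose projection to $X$ is absolutely continuous with respect to $m$ is carried by the zero section.
\end{lem}

\begin{proof}
Suppose not. By ergodicity the projection is a multiple of $m$. The conditional measures $\mathfrak m_x$ are constant along $U$-orbits, and their supports span subspaces $S_x\neq0$. For $\xi\in S_x^*$ put
\[
\psi_x(\xi)=\int\big(1-\exp(-\xi(v)^2)\big)\,d\mathfrak m_x(v).
\]
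This function is continuous, positive off $0$, and non-decreasing along rays. So $\{\psi_x\le\delta\}$ is a bounded neighborhood of $0$ for small $\delta$, and by ergodicity one $\delta$ serves for a.e.\ $x$. The average of $\xi^2$ over this set is a positive definite form on $S_x$. Its dual is a non-zero positive semidefinite $U$-invariant section of $\Sym^2H$.

By ergodicity, the $U$-invariant measurable sections of $\Sym^2H$ form a finite dimensional space. The group $A$ acts on it and preserves the closed pointed cone of positive semidefinite sections, so it fixes a ray. We obtain a section $Q\ne0$ and $\chi\in\R$ with
\[
Q(px)=p_{22}^{\chi}\,Q(x)\qquad(p\in AU).
\]
Recurrence and (F1) give $|\chi|\le2\lambda<2$.

Let $\langle\cdot,\cdot\rangle$ be the non-degenerate symmetric form on $\Sym^2H$ induced by $\omega$. The function $\langle Q(x),Q(k_{\pi/2}x)\rangle$ is $A$-invariant, so it is a constant $c$. By symmetry the same holds with $k_{-\pi/2}$. The Bruhat decomposition of $k_{\beta-\alpha}$ now gives
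\[
\langle Q(k_\alpha x),Q(k_\beta x)\rangle=c\,|\sin(\beta-\alpha)|^{\chi}\qquad\text{for a.e.\ }(x,\alpha,\beta).
\]
The essential span of $\alpha\mapsto Q(k_\alpha x)$ is a $G$-invariant subbundle, hence all of $\Sym^2H$. So the kernel on the left has finite rank, at least $3$. If $c=0$ or $\chi=0$, the kernel on the right has rank at most $1$. Otherwise it has infinite rank, because $|\sin(\cdot-\alpha)|^\chi$ fails to be smooth exactly at $\alpha$ modulo $\pi$. This is a contradiction.
\end{proof}

Choose measurably a unit vector $e_z\in E(z)$. Let $f_{z,r}$ be the linear form on $H(z)$ with kernel $F(u_rz)$ and $f_{z,r}(e_z)=1$. Define a linear map $\Phi_z(r):V_z\to\R^2$ by
\[
\Phi_z(r)(\zeta,v,w)=\big((u_r\zeta u_{-r})_{12},\ f_{z,r}(v+rw)\big).
\]

\begin{lem}\label{nondeg}
For a.e.\ $z$ and every $D\in V_z\setminus Z_z$, all level sets of $r\mapsto\Phi_z(r)D$ on $[0,1]$ are null.
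\end{lem}

\begin{proof}
Suppose $\Phi_z(r)D=(c,t)$ on a set of positive measure. Subtracting $(c\n,te_z,0)$, we may assume $c=t=0$. The first coordinate is a polynomial in $r$ which determines $\zeta$, so $\zeta=0$. It remains to show that
\[
\beta(z)=\max_{(v,w)\ne0}\Leb\{r\in[0,1]:v+rw\in F(u_rz)\}
\]
vanishes a.e. The maximum exists by upper semicontinuity.

If $r$ is a density point of one of these sets, then $\beta(g_tu_rz)\to1$ as $t\to\infty$. So if $\beta>0$ on a set of positive measure, the ergodic theorem gives $\beta=1$ a.e. Applying this at $g_{-t}u_{-2^{t-1}}z$ for all integers $t$, we see that
\[
W(z)=\{(v,w):v+rw\in F(u_rz)\text{ for a.e.\ }r\in\R\}
\]
is non-zero. Since $F$ is invariant under the lower triangular group, $(v,w)\in W(z)$ if and only if the first entry of $h(v,w)$ lies in $F(hz)$ for a.e.\ $h\in G$. Thus $W$ is a $G$-invariant subbundle of $H\oplus H$. It is proper since $F\ne H$, contradicting (F2).
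\end{proof}

\section{Fiber measures at small scales}\label{s3}

\subsection{Neighborhoods of the diagonal}
The next lemma is a measure-theoretic form of Ratner's estimate on orbits that stay close \cite{Ra1}.

\begin{lem}\label{repel}
Let $\sigma$ be a $U$-invariant probability measure on $X\times X$ with first marginal $m$.
\begin{enumerate}
\item For all $C$ and $\epsilon>0$,
\[
\sigma\{(x,\exp_xD):x\in\Omega_C,\ \|D\|_x\le\epsilon,\ D^-\neq0\}\le C'\epsilon^{\theta/8},
\]
where $C'$ depends on $C$ but not on $\sigma$.
\item $\sigma$-almost every pair in $\W$ has the form $(x,u_cx)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $\epsilon$ is small. For a pair in the set, let $j\ge 0$ be the least integer with $\|g_{-j}D^-\|>2^{-\theta j/2}$. By \eqref{equi}, $j\ge\frac12\log(1/\epsilon)-O(1)$. The image of the pair under $g_{-j}$ lies in the set $S_j$ of pairs $(z,\exp_zD_1)$ with
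\[
\inj(z)\ge C^{-1}2^{-\theta j/10},\qquad \|D_1^-\|_z\asymp2^{-\theta j/2},\qquad \|D_1^+\|_z\le C2^{-\theta j}.
\]

Start from a pair in $S_j$ and apply $u_r$ with $|r|\le1$. The vector $u_rD_1$ stays within the injectivity radius. Its part $(u_rD_1)^+$ is a polynomial of degree at most $2$ in $r$, whose non-constant part has size $\asymp\|D_1^-\|_z$. So the pair lies in $S_j$ only for a set of $r$ of measure $\ll_C2^{-\theta j/4}$. The measure $g_{-j}\sigma$ is $U$-invariant, hence $(g_{-j}\sigma)(S_j)\ll_C2^{-\theta j/4}$. Summing over $j$ gives (1).

(2) On $\W$ the vector $D=(c\n,v,0)$ is unique, and therefore constant along $U$-orbits. Lemma \ref{tight}, applied to the law of $(x,v)$, gives $v=0$.
\end{proof}

\subsection{Adapted balls}
Fix $C$ and a compact set $\K\subset\Omega_C$ of positive measure with the following properties. The bundles $E,F$ are continuous on $\K$. For $z\in\K$, $t\ge0$ and unit vectors $e\in E(z)$, $f\in F(z)$,
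\[
\|e\|_{g_tz}\ge C^{-1},\qquad\|f\|_{g_tz}\le C2^{-\theta t}\|e\|_{g_tz}.
\]
Such a set exists if $\theta$ is small. From now on implied constants may depend on $\K$.

For $x\in X$ and an integer $k\ge0$, put $z=g_{-k}x$ and $\tau_k(x)=\log(\|e\|_x/\|e\|_z)$, where $0\ne e\in E(x)$. For $D\in V_x$ with $g_{-k}D=(\zeta,v,w)$, define
\begin{gather*}
N_k(D)=\max\big(2^k|\zeta|,\ 2^{k/2+\tau_k(x)}\|v\|_z,\ 2^{k/2+\tau_k(x)}\|w\|_z\big),\\
N_k^\perp(D)=\min_{D'\in Z_x}N_k(D-D'),\qquad B_k(x,\kappa)=\exp_x\{N_k\le\kappa\}.
\end{gather*}
Then $N_k=\|\cdot\|_x$ on $Z_x$. Also $N_{k+1}\le C_0N_k$ and $N^\perp_{k+1}\le C_0N^\perp_k$, for an absolute constant $C_0>1$.

Let $\Lambda_k(x)$ be the norm of the identity map $(H(x),\|\cdot\|_z)\to(H(x),\|\cdot\|_x)$. We call $(x,k)$ \emph{good} if $x,z\in\K$. In that case the choice of $\K$ gives $\Lambda_k(x)\asymp2^{\tau_k(x)}\gg1$ and
\begin{equation}\label{align}
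D=\big(2^k\zeta_{12}\n,\ 2^{k/2}v_E,\ 0\big)+O\big(2^{-\theta k}N_k(D)\big)\quad\text{in the norm }\|\cdot\|_x ,
\end{equation}
where $v_E$ is the projection of $v$ to $E(z)$ along $F(z)$. In particular $\|D\|_x\le C_1N_k(D)$ for a constant $C_1\ge1$.

Let $\kappa_0>0$ be small in terms of $\K$. Suppose $(x,k)$ is good and $x'\in B_k(x,\kappa_0)$. Let $\Pi:H(x)\to H(x')$ be the projection along the tautological plane of $x'$. It does not change when both points are moved by an element of $G$. It is $2$-bi-Lipschitz for the Hodge norms at $x,x'$, and also for those at $g_{-k}x,g_{-k}x'$. Hence
\begin{equation}\label{samelevel}
\Lambda_k(x')\asymp\Lambda_k(x)\asymp2^{\tau_k(x)}.
\end{equation}

For the rest of this section $\mu$ is a joining of $Y$ and $X$, and $d=\dim X$.

\begin{lem}\label{cover}
For $k\ge0$, $0<\kappa'\le\kappa\le\kappa_0$ and every Borel set $S\subset Y\times X$,
\[
\int_{(x,k)\ \mathrm{good}}\frac{\mu_y(S_y\cap B_k(x,\kappa))}{\mu_y(B_k(x,\kappa'))}\,d\mu(y,x)\ll(\kappa/\kappa')^d\,\mu(S).
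\]
\end{lem}

\begin{proof}
Let $Q(z;\delta_1,\delta_2)=\exp_z\{|\zeta|\le\delta_1,\ \|v\|_z,\|w\|_z\le\delta_2\}$. Suppose $z$ is near $\K$, the $\delta_i$ are small, and $\delta_2^2\ll\delta_1$. Take $z_1,z_2\in Q(z;\delta_1,\delta_2)$ whose coordinates differ by at most $s\delta_1$ in $\zeta$ and by at most $s\delta_2$ in $v,w$, where $s\le2$.

The tautological planes of $z_1$ and $z$ differ by $O(\delta_2)$. Decompose the difference of the periods of $z_2$ and $z_1$, before rescaling, according to the splitting at $z_1$. Its tautological part is $O(s\delta_1+s\delta_2^2)$, and its part in $H(z_1)$ is $O(s\delta_2)$. Therefore
\begin{equation}\label{box}
z_2\in Q\big(z_1;O(s\delta_1),O(s\delta_2)\big).
\end{equation}

Fix $x'$, and let $R$ be the set of $x$ with $(x,k)$ good and $x'\in B_k(x,\kappa)$. Put $\delta_1=\kappa2^{-k}$ and $\delta_2=\kappa2^{-k/2}\Lambda_k(x')^{-1}$. If $R$ is not empty, \eqref{samelevel} shows that $\delta_2^2\ll\delta_1$. It also shows that $g_{-k}B_k(x,\kappa)$ is a box at $g_{-k}x$ with sides comparable to $\delta_1,\delta_2$, for every $x\in R$.

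By \eqref{box}, $g_{-k}R\subset Q(g_{-k}x';O(\delta_1),O(\delta_2))$. Subdivide this box and use \eqref{box} again. This splits $R$ into $O((\kappa/\kappa')^d)$ sets $R_i$ such that $R_i\subset B_k(x,\kappa')$ for all $x\in R_i$. Hence
\[
\int_R\frac{d\mu_y(x)}{\mu_y(B_k(x,\kappa'))}\ll(\kappa/\kappa')^d .
\]
Now integrate over $x'\in S_y$ with respect to $\mu_y$, and then over $y$.
\end{proof}

\subsection{Mass away from the plane $Z_x$}
Put $\sigma_\mu=\int\mu_y\times\mu_y\,d\nu(y)$.

\begin{prop}\label{growth}
Suppose $\sigma_\mu(\W)=0$, and let $0<\kappa_1\le\kappa_0$. There exist $\eta>0$ and a set of integers $k$ of positive lower density with the following property. The set $\mathcal G_k$ of $(y,x)$ such that $(x,k)$ is good and
\[
\mu_y\big(\exp_x\{N_k\le\kappa_1,\ N_k^\perp\ge\eta\}\big)\ge\eta\,\mu_y(B_k(x,\kappa_0))
\]
satisfies $\mu(\mathcal G_k)\ge\eta$.
\end{prop}

\begin{proof}
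Put $\kappa=\kappa_1/(2+C_1)$. For $x\in\K$ set
\[
A_k(x)=\exp_x\{\|D\|_x\le\kappa,\ N_k^\perp(D)\le\kappa\},\qquad F_k=\mu_y(A_k(x)).
\]
If $(x,k)$ is good, then
\begin{equation}\label{sand}
A_k(x)\subset B_k(x,\kappa_1),\qquad A_{k+j}(x)\supset B_k(x,\kappa C_1^{-1}C_0^{-j})\quad(j\ge0).
\end{equation}
In that case $g_{-k}A_k(x)$ also lies in a ball of radius $O(2^{-k/2})$ about $g_{-k}x\in\Omega_C$. Lemma \ref{repel}(1), applied to $g_{-k}\sigma_\mu$, shows that the integral of $F_k$ over the good set is $\ll2^{-\theta k/16}$. By the Borel--Cantelli lemma, for a.e.\ $(y,x)$ we have $F_k\le2^{-\theta k/20}$ at all large good $k$.

If $(x,k)$ is good, let $k+j_k$ be the next good time, and put $d_k=\log^+(F_k/F_{k+j_k})$. Otherwise put $d_k=0$. Telescoping and Fatou's lemma give
\begin{equation}\label{mean}
\liminf_{K\to\infty}\frac1K\sum_{k<K}\int d_k\,d\mu\ge\frac\theta{20}\,m(\K)>0 .
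\end{equation}
On the good set define
\[
R_k=\sum_{j\ge0}(2C_0^d)^{-j}\,\frac{\mu_y(B_k(x,\kappa_0))}{\mu_y(B_k(x,\kappa C_1^{-1}C_0^{-j}))}.
\]
By Lemma \ref{cover}, the integrals of the $R_k$ are bounded. By \eqref{sand},
\[
d_k\le\log^+R_k+j_k\log(2C_0^d).
\]
Here $j_k$ is the first return time to $\K$ evaluated at $g_{-k}x$, and this return time is integrable by Kac's lemma. So the family $(d_k)$ is uniformly integrable.

Together with \eqref{mean}, this yields $\eta_0>0$, $j_0$ and $R_0$ such that, for a set of $k$ of positive lower density,
\[
\mu\{d_k\ge\eta_0,\ j_k\le j_0,\ R_k\le R_0\}\ge\eta_0 .
\]
At a point of this set, $A_k(x)\setminus A_{k+j_k}(x)$ has $\mu_y$-measure at least
\[
(1-2^{-\eta_0})F_k\ge(1-2^{-\eta_0})R_0^{-1}\mu_y(B_k(x,\kappa_0)).
\]
It is contained in $\exp_x\{N_k\le\kappa_1,\ N_k^\perp\ge\kappa C_0^{-j_0}\}$. This proves the proposition.
\end{proof}

\section{Window lemma for the cocycle}\label{s4}

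For $z\in X$ and $r\in[0,1]$ put $\ell_k(z,r)=\log\|e_z\|_{g_ku_rz}$. Let $z,r,\xi$ be independent random variables, with $z$ of law $m$ and $r,\xi$ uniform on $[0,1]$. We call
\[
s=\ell_k(z,r)+\xi
\]
the \emph{level}. Let $[r]_j$ be the left endpoint of the dyadic interval of length $2^{-j}$ containing $r$. The following lemma says that a typical level set gives each window its expected share.

\begin{lem}[Window lemma]\label{window}
There is a set $\mathcal N\subset\mathbb N$ of density one with the following property. For every $j$, the expected total variation distance between the uniform law and the conditional law of $[r]_j$ given $(z,s)$ tends to $0$ as $k\to\infty$ in $\mathcal N$.
\end{lem}

\begin{proof}
Let $h_k$ be the differential entropy of $s$ conditional on $z$. Since $\xi$ is independent and $|\ell_k|\le k/2+1$, we have $0\le h_k\le\log(k+3)$.

Write $r=[r]_j+2^{-j}r'$ and $z'=g_ju_{[r]_j}z$. For $k\ge j$ we have $g_ku_rz=g_{k-j}u_{r'}z'$. Since $E$ is $AU$-invariant,
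\[
\ell_k(z,r)=\ell_{k-j}(z',r')+\ell_j(z,[r]_j).
\]
The point $z'$ has law $m$, the variable $r'$ is uniform and independent of $(z,[r]_j)$, and differential entropy is invariant under translation. So the entropy of $s$ conditional on $(z,[r]_j)$ is $h_{k-j}$. The conditional mutual information is therefore
\[
I(s;[r]_j\mid z)=h_k-h_{k-j}\ge0 .
\]
The sum of these numbers over $k\le K$ is at most $j\log(K+3)$. Hence they tend to $0$ along a set of density one, which by a diagonal argument can be taken independent of $j$. Pinsker's inequality finishes the proof.
\end{proof}

Let $\tilde r$ be a conditionally independent copy of $r$ given $(z,s)$.

\begin{cor}\label{separate}
For all $\eta,\delta>0$ there is $\gamma>0$ such that the following holds for all large $k\in\mathcal N$. If $D\in V_z$ is a random vector which is conditionally independent of $(r,\tilde r)$ given $(z,s)$, then
\[
\mathbb P\big(\|D\|_z\le1,\ \operatorname{dist}(D,Z_z)\ge\eta,\ |\Phi_z(r)D-\Phi_z(\tilde r)D|\le\gamma\big)\le\delta .
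\]
\end{cor}

\begin{proof}
Let $\epsilon_z(\gamma)$ be the supremum, over $D$ with $\|D\|_z\le1$ and $\operatorname{dist}(D,Z_z)\ge\eta$, of the Lebesgue measure of
\[
\{(r_1,r_2)\in[0,1]^2:|\Phi_z(r_1)D-\Phi_z(r_2)D|\le5\gamma\}.
\]
By Lemma \ref{nondeg} and compactness, $\epsilon_z(\gamma)\to0$ as $\gamma\to0$, for a.e.\ $z$. Fix $\gamma$ with $\int\epsilon_z(\gamma)\,dm<\delta/6$. Then fix $j$ and linear maps $\Phi'_z([r]_j)$ such that $\|\Phi_z(r)-\Phi'_z([r]_j)\|\le\gamma$ outside a set of $(m\times\Leb)$-measure $\delta/6$.

Both $(z,r)$ and $(z,\tilde r)$ have law $m\times\Leb$. So, up to probability $2\delta/6$, the event in the statement implies
\[
|\Phi'_z([r]_j)D-\Phi'_z([\tilde r]_j)D|\le3\gamma .
\]
By Lemma \ref{window} we may replace $r,\tilde r$ here by uniform variables, independent of each other and of $(z,D)$, at a cost of $\delta/6$. Passing back to $\Phi_z$ costs $2\delta/6$. The remaining event has probability less than $\delta/6$ by the choice of $\gamma$.
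\end{proof}

\section{Joining classification}\label{s5}

Let $\mu$ be an ergodic joining of $Y$ and $X$. We give $Y$ a Polish topology. A point is \emph{generic} if it satisfies the ergodic theorem for all products of a function in $C_c(X)$ with a member of a fixed countable separating algebra of bounded functions on $Y$.

\begin{lem}\label{shift}
If $(y,x)$ and $(y,u_cx)$ are both generic for $\mu$ and $c\neq0$, then $\mu=\nu\times m$.
\end{lem}

\begin{proof}
The second point is also generic for $(\id\times u_c)\mu$, so this measure equals $\mu$. Thus a.e.\ $\mu_y$ is $u_c$-invariant. Their average $m$ is $u_c$-ergodic, so $\mu_y=m$.
\end{proof}

\subsection{Leafwise measures}
Let $x,x'$ be Oseledets regular points of $\bigcup_C\Omega_C$, with $x$ generic for $g_{-t}$, and suppose $x'\in\exp_xZ_x$. Their backward geodesics are asymptotic and return to a compact set with gaps $o(t)$. So by (F1) every vector of $T$ has the same backward growth rate at $x$ and at $x'$. Moreover $E(x)\subset H(x')$, since the periods of $x'$ are $(a+cb+e,b)$ with $e\in E(x)$. Hence $E(x')=E(x)$. The planes $\exp_xZ_x$ therefore form a measurable foliation.

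Let $\mu^Z_p$, for $p=(y,x)$, be the leafwise measures of $\mu$ along the leaves $\{y\}\times\exp_xZ_x$. They can be constructed as in \cite[\S4.1]{BQ}, from the action of $\R^2$ on the triples $(y,x,e)$ with $0\ne e\in E(x)$. Each $\mu_p^Z$ is a Radon measure on $Z_x$, defined up to a scalar, with $0$ in its support. On a conull set we have:
\begin{itemize}
\item $\mu^Z_{u_rp}\propto\mu_p^Z$;
\item if $p'=(y,\exp_xD)$ with $D\in Z_x$, then $\mu^Z_{p'}$ is proportional to the translate of $\mu^Z_p$ by $-D$.
\end{itemize}
Let $\Sigma_p\subset Z_x$ be the closed group of translations which preserve $\mu^Z_p$ up to a scalar. It is constant along $U$-orbits.

\subsection{Extra invariance}

\begin{prop}\label{drift}
If $\sigma_\mu(\W)=0$, then $\Sigma_p\ne0$ for a.e.\ $p$.
\end{prop}

\begin{proof}
Otherwise $\Sigma_p=0$ a.e., by ergodicity.

\smallskip
\noindent{\bf Step 1: two times on one level.}
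Fix $k$. Choose $p=(y,x)$ with law $\mu$, put $z=g_{-k}x$, and take $r,s,\tilde r$ as in section \ref{s4}, independently of $y$ given $z$. Put
\[
q_1=u_{2^kr}p=(y_1,x_1),\qquad q_2=u_{2^k\tilde r}p=(y_2,x_2).
\]
Both points have law $\mu$, and $|\tau_k(x_i)-s|\le2$. For $D=(\zeta,v,w)\in V_z$ write
\[
\hat D=(2^k\zeta,\ 2^{k/2+s}v,\ 2^{k/2+s}w),\qquad D_1=g_ku_rD,\qquad D_2=g_ku_{\tilde r}D .
\]
There is an absolute constant $C_2\ge1$ such that $N_k(D_i)$ is within a factor $C_2$ of $\|\hat D\|_z$, and $N_k^\perp(D_i)$ is within a factor $C_2$ of $\operatorname{dist}(\hat D,Z_z)$.

Let $\mathcal B=\{D:\|\hat D\|_z\le\kappa_0/C_2\}$ and $\kappa_1=\kappa_0/C_2^2$. The image of $\mathcal B$ under $D\mapsto\exp_{x_i}D_i$ lies between $B_k(x_i,\kappa_1)$ and $B_k(x_i,\kappa_0)$. Given $(p,s)$, choose $D\in\mathcal B$ according to the normalized pull-back of $g_{-k}\mu_y$ by $\exp_z$, independently of $(r,\tilde r)$. If $\exp_z$ is not defined and injective on $\mathcal B$, put $D=0$; this does not occur when one of the $(x_i,k)$ is good. Set
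\[
q_i'=(y_i,x_i')=(y_i,\exp_{x_i}D_i).
\]
The element of $U$ which takes $q_1$ to $q_2$ also takes $q_1'$ to $q_2'$.

\smallskip
\noindent{\bf Step 2: a configuration of positive probability.}
Take $\eta$ from Proposition \ref{growth}. Let $k$ be large and belong both to the set given there and to $\mathcal N$; there are infinitely many such $k$. The points $q_1,q_2$ are independent and identically distributed given $(p,s)$. By the Cauchy--Schwarz inequality, both lie in $\mathcal G_k$ with probability at least $\eta^2$. Hence
\[
\mathbb P\big(q_1,q_2\in\mathcal G_k,\ \operatorname{dist}(\hat D,Z_z)\ge\eta/C_2\big)\ge\eta^3 .
\]
By Corollary \ref{separate} there is $\gamma>0$, independent of $k$, such that with probability at least $\eta^3/2$ we have
\begin{equation}\label{config}
(x_1,k)\text{ and }(x_2,k)\text{ are good},\qquad|\Phi_z(r)\hat D-\Phi_z(\tilde r)\hat D|\ge\gamma .
\end{equation}

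Normalize $\mu_p^Z$ so that a fixed bump function of the norm has integral $1$. By Lusin's theorem, choose a compact set $\Q\subset Y\times X$ of measure close to $1$ on which $E$ and $\mu^Z_p$ are continuous. We take $\Q$ inside the conull set where the properties above hold and $\Sigma_p=0$. Choose also a compact set $\K'\supset\K$ of measure close to $1$ on which $E$ is continuous. Let $S$ be the set of $(y,x)$ with $(y,x)\notin\Q$ or $g_{-k}x\notin\K'$. By Lemma \ref{cover} with $\kappa=\kappa_0$ and $\kappa'=\kappa_1$,
\[
\mathbb P\big((x_i,k)\text{ good},\ q_i'\in S\big)\ll\mu(S).
\]
So we can fix $\Q$ and $\K'$ such that, for infinitely many $k$, some configuration satisfies \eqref{config} and
\[
q_1,q_2,q_1',q_2'\in\Q,\qquad g_{-k}x_1'\in\K'.
\]

\smallskip
\noindent{\bf Step 3: comparison of the lines.}
Fix such a configuration for each such $k$. Put $e=2^{-s}e_z$. This vector spans $E(x_1)=E(x_2)$, and its norm at each $x_i$ lies in $[1/2,1]$. Write $(c_1,t_1)=\Phi_z(r)\hat D$ and $(c_2,t_2)=\Phi_z(\tilde r)\hat D$. These vectors are bounded, and \eqref{align} gives
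\begin{equation}\label{Di}
D_i=(c_i\n,\ t_ie,\ 0)+O(2^{-\theta k}).
\end{equation}

We claim that $E(x_1')=E(x_2')$ contains a vector $e'$ with $\|e'-e\|_{x_i}\to0$ for both $i=1,2$. The points $g_{-k}x_1$ and $g_{-k}x_1'$ lie in $\K'$, at distance tending to $0$. So there is $e'\in E(x_1')$ with
\[
\|e'-\Pi e\|_{g_{-k}x_1'}=o(\|e\|_z).
\]
The same estimate holds at $g_{-k}x_2'$, which differs from $g_{-k}x_1'$ by a bounded element of $U$. By \eqref{samelevel}, $\|e'-\Pi e\|_{x_i'}=o(2^s\|e\|_z)=o(1)$. Finally, \eqref{Di} shows that the symplectic pairings of $e$ with both periods of $x_i'$ tend to $0$. Hence $\|\Pi e-e\|_{x_i}\to0$, and the claim follows.

\smallskip
\noindent{\bf Step 4: passing to the limit.}
Express $\mu^Z_{q_i}$ in the basis $(\n,e)$ and $\mu^Z_{q_i'}$ in the basis $(\n,e')$. We obtain measures $\vartheta_i,\vartheta_i'$ on $\R^2$ with $\vartheta_1\propto\vartheta_2$ and $\vartheta'_1\propto\vartheta'_2$. Pass to a subsequence along which the four points of $\Q$, the bases and the $(c_i,t_i)$ converge. The four measures converge to non-zero limits, so both proportionalities persist.

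In the limit, $q_i'$ lies on the leaf of $q_i$ by \eqref{Di}, and the two bases on this leaf agree by Step 3. So $\vartheta_i'$ is proportional to the translate of $\vartheta_i$ by $-(c_i,t_i)$. It follows that $\vartheta_1$ is proportional to its translate by $(c_1-c_2,t_1-t_2)$. This vector is non-zero by \eqref{config}. Thus $\Sigma_{q_1}\neq0$ at a point $q_1\in\Q$, a contradiction.
\end{proof}

\subsection{Invariance along the Oseledets line}
We call the curves $\{\exp_x(0,e,0):e\in E(x)\}$ the \emph{$E$-lines}.

\begin{prop}\label{lines}
If the leafwise measures of $\mu$ along the $E$-lines are Lebesgue measure, then $\mu=\nu\times m$.
\end{prop}

\begin{proof}
Let $\varphi\ge0$ be a bounded function on $Y$, and let $fm$ be the projection of $\varphi\mu$ to $X$. Both $m$ and $fm$ have Lebesgue leafwise measures along the $E$-lines. So $f$ is measurable with respect to the $\sigma$-algebra $\mathfrak F$ of unions of $E$-lines. It suffices to show that $\mathfrak F$ is trivial.

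Since $\mathfrak F$ is $AU$-invariant, so is the relatively independent product $\sigma=m\times_{\mathfrak F}m$. Its ergodic components $\sigma'$ have marginals $m$. They are $A$-ergodic by the Mautner phenomenon. The measure $\sigma$ has Lebesgue leafwise measures along the $E$-lines of the second factor. Two typical points on such a line are backward asymptotic, so they belong to the same component. Hence, for a.e.\ $\sigma'$ and $\sigma'$-a.e.\ $(x,x')$, the support of $\sigma'$ contains $\{x\}$ times the $E$-line of $x'$.

Apply (F3) to $\sigma'$, taking $\mathbb L$ minimal, and put $\mathbb L_0=\{v:(0,v)\in\mathbb L\}$. Then $E(x')\subset\mathbb L_0$. The space $\mathbb L_0$ is constant along $G$-orbits and $\sigma'$ is $G$-invariant. So $\mathbb L_0$ contains the essential span of the lines $E(hx')$, $h\in G$, which is $H(x')$ by (F2).

Now $\mathbb L_0$ is locally constant, and on an open piece of the support $x'$ ranges over a set of positive $m$-measure. The corresponding spaces $H(x')$ span $T$, because the rank is at least $2$. Thus $\mathbb L_0=T$. Since the first marginal of $\sigma'$ is $m$, we get $\mathbb L=T\oplus T$. So $\sigma'$ is absolutely continuous with respect to $m\times m$, and equal to it by ergodicity. Hence $\sigma=m\times m$, and $\mathfrak F$ is trivial.
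\end{proof}

\subsection{Proof of Theorem \ref{A}}
Assume $\mu\ne\nu\times m$.

Suppose first that $\sigma_\mu(\W)>0$. By Lemmas \ref{repel}(2) and \ref{shift}, $\sigma_\mu$ gives positive mass to the diagonal, so the measures $\mu_y$ have atoms. The function $\mu_y(\{x\})$ is $U$-invariant, hence a positive constant. Thus $\mu_y$ is uniform on a finite set of fixed cardinality, as required.

Suppose now that $\sigma_\mu(\W)=0$; we derive a contradiction. By Proposition \ref{drift}, $\Sigma_p\ne0$ a.e. For a.e.\ $p$, the measure $\mu_p^Z$ is carried by generic points. So Lemma \ref{shift} shows that $\Sigma_p$ meets the axis $\R\n$ only in $0$. Therefore $\Sigma_p$ is a line, an infinite cyclic group or a lattice.

Unless $\Sigma_p$ is the axis $E(x)$, it determines a non-zero vector $e\in E(x)$ up to sign. For a line, take $e$ with $(\n,e,0)\in\Sigma_p$. For a cyclic group, take the $E$-component of a generator. For a lattice, take $e$ such that $\n$ and $e$ span a parallelogram of the same area as a fundamental domain. This vector is constant along $U$-orbits, which Lemma \ref{tight} forbids.

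So $\Sigma_p=E(x)$, and translations by $E(x)$ multiply $\mu_p^Z$ by a character. If the character were non-trivial, the vector on which it equals $2$ would again contradict Lemma \ref{tight}. Thus $\mu_p^Z$ is invariant under $E(x)$, and the leafwise measures of $\mu$ along the $E$-lines are Lebesgue measure. By Proposition \ref{lines}, $\mu=\nu\times m$, a contradiction. \qed

\subsection{Proof of Theorem \ref{B}}
By Theorem \ref{A}, $\mu$ has finite fibers over both factors. Take $Y=X_1$ and $X=X_2$, and let $n$ be the number of atoms of $\mu_y$. For $t\in\R$, the measure $\mu^t=(g_t\times g_t)\mu$ is an ergodic joining with fibers $\mu^t_y=g_t\mu_{g_{-t}y}$. These converge in measure to $\mu_y$ as $t\to0$. Put $\sigma_t=\int\mu_y\times\mu^t_y\,dm_1(y)$.

Choose $C$ with $m_2(\Omega_C)>3/4$, and then $\epsilon$ with $C'\epsilon^{\theta/8}<1/(4n)$. For small $t$, the pairs $(x,\exp_xD)$ with $x\in\Omega_C$ and $\|D\|_x\le\epsilon$ have $\sigma_t$-measure at least $1/(2n)$. By Lemma \ref{repel}, the pairs $(x,u_cx)$ have positive $\sigma_t$-measure. Comparing generic points, we get
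\[
\mu^t=(\id\times u_{c(t)})\mu
\]
for some $c(t)$. The set of $t$ for which such an identity holds is a group, so it is $\R$. The number $c(t)$ is unique, by the proof of Lemma \ref{shift}. Hence $c(t+t')=c(t)+2^tc(t')$. By symmetry in $t$ and $t'$, we have $c(t)=c_0(1-2^t)$ for a constant $c_0$. Therefore $(\id\times u_{c_0})\mu$ is $AU$-invariant.

By (F3) this measure is $G$-invariant and affine. Both projections of $\mathbb L$ are onto, since the marginals are $m_1$ and $m_2$. Both are injective: a kernel vector would add two real parameters to a fiber, subject only to one condition on the area, whereas the fibers are finite. So $\mathbb L$ is the graph of an isomorphism $L$. It preserves area on a set of positive measure, and hence it is symplectic. \qed

\section{The earthquake flow}

We prove Theorem \ref{C}. By \cite{Mi} we may work with $X=\mathcal Q^1\mathcal M_g$. Here $T$ is the anti-invariant cohomology of the orientation cover and has dimension $6g-6$. So different genera are disjoint by Theorem \ref{B}. It remains to show that an ergodic finite linear self-joining $\mu$ is the diagonal one. Let $L$ be the linear map defining $\mu$ near a typical point $(x,x')$.

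\begin{lem}
The map $L$ takes $H^{1,0}(x)\subset T\otimes\mathbb C$ to $H^{1,0}(x')$.
\end{lem}

\begin{proof}
The maps $h\mapsto H^{1,0}(hx)$ and $h\mapsto L^{-1}H^{1,0}(hx')$ are holomorphic maps from the disc $\mathrm{SO}(2)\backslash G$ to the Siegel space of $(T,\omega)$. We realize this space as a bounded domain in the Lagrangian Grassmannian.

The Lyapunov spectrum on $T$ is simple \cite{BDGGS} and symmetric, so it does not contain $0$. Hence for a.e.\ $\alpha$ there is a subspace $W\subset T$ of half dimension on which $\|\cdot\|_{g_tk_\alpha x}\to0$. By recurrence for $\mu$, the norm of $L$ is bounded along a sequence $t_i\to\infty$. So $\|L\,\cdot\|_{g_{t_i}k_\alpha x'}\to0$ on $W$ as well.

Let $J_i$ be complex structures compatible with $\omega$ whose norms tend to $0$ on $W$. Write $J_i=J_0P_i$, with $P_i$ symplectic and positive definite for the norm of $J_0$. Half of the eigenvalues of $P_i$ tend to $0$, the others tend to $\infty$, and the sum $W_i$ of the small eigenspaces tends to $W$. Since $J_i\to0$ on $W_i$, the $\pm\sqrt{-1}$-eigenspaces of $J_i$ tend to $W\otimes\mathbb C$.

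Thus our two bounded holomorphic maps have the same radial limits almost everywhere. By the theorem of F. and M. Riesz they coincide.
\end{proof}

Regard $L$ as a local biholomorphism of the cotangent bundle of Teichm\"uller space, on the open set of differentials with simple zeros. In period coordinates, the tangent space at $q$ to the cotangent fiber is $\{[q'/\sqrt q]\}=H^{1,0}$, where $q'$ ranges over the holomorphic quadratic differentials. By the lemma and continuity, $L$ takes fibers to fibers.

In these coordinates the Liouville form at $q$ is a constant multiple of $\omega([\sqrt q],\cdot)$; see \cite{BKN}. So $L$ preserves it. Hence $L$ is the cotangent lift of a local biholomorphism of Teichm\"uller space, and it is linear on each fiber.

This linear map preserves the $L^1$-norm, which is the area, on an open set. The norm is real analytic off a complex hypersurface, so the map is an isometry. By Royden's theorem \cite{Ro}, such an isometry is induced by a conformal map, up to a scalar of modulus one. Thus $x'$ is a rotation of $x$ throughout an open piece of the support of $\mu$.

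There are countably many changes of marking. After composing $L$ with one of them, a set of positive measure of period vectors $a+\sqrt{-1}\,b$ consists of eigenvectors of $L$. So $L$ is a scalar, and $L=\pm1$ because it is real and symplectic. Since $-1$ acts trivially on quadratic differentials, $\mu$ gives positive mass to the diagonal. By ergodicity it is the diagonal joining. \qed

\end{document}
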